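\documentclass[12pt,twoside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Mi}{M^{\mathrm{int}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\title{On an instability mechanism beyond the logarithmic scale}
\author{Claude}
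\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit an instability mechanism for inverse problems that is stronger than exponential ill-posedness. For every $N$ there are smooth non-trapping metrics on the disc, with strictly convex boundary and arbitrarily $C^1$ close to the Euclidean metric, whose geodesic X-ray transform is injective but satisfies no stability estimate with $N$ iterated logarithms in any Sobolev norms. This behaviour is generic in open sets of metrics described by nested layers of conjugate points. We also give examples in which the optimal modulus of continuity has any prescribed number of logarithms, and we identify its exponent. In particular, double logarithmic stability can be optimal. For real-analytic metrics with conjugate points the optimal modulus has exactly one logarithm.
\end{abstract}

\maketitle

\section{Introduction}

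This article asks how ill-posed a uniquely solvable inverse problem with smooth coefficients can be. We show that no fixed number of iterated logarithms bounds the ill-posedness, and that this is already so for the geodesic X-ray transform on a disc. The relevant earlier results are the following.

\begin{itemize}
\item The Calder\'on problem is logarithmically stable \cite{Al88}, and Mandache \cite{Ma01} proved that the logarithm cannot be avoided. Koch, R\"uland and Salo \cite{KRS21} traced such lower bounds to three mechanisms: strong smoothing, the iteration of a small gain of regularity, and microlocal smoothing. Each of these produces at most one logarithm.
\item Estimates with two or three logarithms have been proved for the Calder\'on problem with partial data \cite{HW06,CDR16}, for Gel'fand's problem \cite{BKL17,BILL20}, for the continuation of waves \cite{FO25} and for a fractional Calder\'on problem \cite{BR26}. The last four papers ask whether the additional logarithms are needed.
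\item The geodesic X-ray transform is Lipschitz stable on simple manifolds \cite{SU04}, and in dimensions $\geq 3$ in the presence of a strictly convex function \cite{UV16}. On surfaces, singularities at conjugate points can cancel \cite{SU12,MSU15}. This rules out H\"older stability \cite[Section 6.2.2]{KRS21}, and it is suggested there that analytic or Gevrey metrics should allow at best logarithmic stability. See \cite{BMO26} for results of this kind on the light ray transform.
\item On real-analytic non-trapping surfaces with strictly convex boundary the transform is nevertheless injective, see \cite{MST23} and the survey \cite{JR26}.
\end{itemize}

We are not aware of an earlier inverse problem in PDE or integral geometry, with smooth coefficients and a unique solution, for which logarithmic stability under Sobolev a priori bounds has been shown to fail.

We now fix the set-up. Let $M \subset \R^2$ be the closed unit disc. Let $\cM$ be the set of smooth metrics on $M$ that are non-trapping and make $\partial M$ strictly convex, with the $C^\infty$ topology. For $g \in \cM$ and a maximal unit speed geodesic $\gamma$ put
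\[
I_g f(\gamma) = \int f(\gamma(t))\,dt .
\]
Given $s \in \R$, $\delta>0$ and $k \in \N$, we look for the nondecreasing functions $\omega$ such that
\begin{equation}\label{eq:stab}
\norm{f}_{H^s} \leq \omega(\norm{I_g f}_{C^k}) \quad \text{for all } f \in C_c^\infty(\Mi) \text{ with } \norm{f}_{H^{s+\delta}} \leq 1 .
\end{equation}
If $I_g$ is injective on $L^2(M)$ and $s \geq 0$, then by compactness \eqref{eq:stab} holds with some $\omega$ that tends to $0$ at $0$. Three questions arise.
\begin{itemize}
\item[(Q1)] Does injectivity always come with logarithmic stability?
\item[(Q2)] If not, is a fixed number of logarithms enough? Can two logarithms be optimal?
\item[(Q3)] Does the answer depend on whether the metric is analytic or only smooth?
\end{itemize}

\subsection{Instability through iterated cloaking}

Write $\log^{(N)}$ for the $N$-fold composition of the logarithm. Our main result gives a negative answer to (Q1) and to the first part of (Q2).

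\begin{theorem}\label{thm:main}
Let $N \geq 1$. Every metric in $\cM$, in particular the Euclidean one, is a $C^1$ limit of metrics $g \in \cM$ with the following two properties. The transform $I_g$ is injective on $L^2(M)$. There is no choice of $s \in \R$, $k \in \N$ and $\delta,\beta,C>0$ for which \eqref{eq:stab} holds with
\[
\omega(t) \leq C \big(\log^{(N)} \tfrac1t\big)^{-\beta} \quad \text{for $t$ small.}
\]
\end{theorem}

The number of logarithms is bounded below by a geometric quantity. By a \emph{conjugate pair} on a geodesic segment we mean two points that are conjugate along it.

\begin{definition}\label{def:shield}
Let $\Omega \Subset \Omega' \Subset \Mi$ be connected open sets. We call $\Omega' \setminus \ol\Omega$ a \emph{shield} for $g \in \cM$ if it contains a smooth simple closed curve $\Sigma$ with the following property. Every maximal geodesic that meets $\ol\Omega$ has a segment in $\Omega'\setminus\ol\Omega$ which meets $\Sigma$ exactly once, transversally, and which contains one conjugate pair before the crossing and one after it.

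We say that $g$ has \emph{depth} $N$, and write $g \in \cU_N$, if there are $\Omega_0 \Subset \dots \Subset \Omega_N$ such that $\Omega_0$ contains a geodesic segment with a conjugate pair and each $\Omega_j \setminus \ol\Omega_{j-1}$ is a shield.
\end{definition}

\begin{theorem}\label{thm:generic}
Let $N \geq 0$. The set $\cU_N$ is open in $\cM$ and dense for the $C^1$ topology. For all $g$ in a residual subset of $\cU_N$, the transform $I_g$ is injective on $L^2(M)$, and every estimate \eqref{eq:stab} satisfies
\begin{equation}\label{eq:limsup}
\limsup_{t \to 0}\ \omega(t) \big(\log^{(N+1)} \tfrac1t\big)^{\beta} = \infty \quad \text{for all } \beta>\delta .
\end{equation}
\end{theorem}

Theorem \ref{thm:main} is an immediate consequence. The mechanism has two ingredients.
\begin{itemize}
\item[(i)] In an analytic region, a segment with a conjugate pair can produce all data of high frequency. A function on the nearby geodesics with frequencies $\geq L$ is, up to an error $\exp(-L^c)$, the transform of a function supported along the segment. This is a quantitative form of the cancellation found in \cite{MSU15}.
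\item[(ii)] A faint and fine grating placed between two such segments changes the coordinates of a geodesic by a small, rapidly oscillating map. The two segments then disagree about what high frequency means. As a result \emph{every} function of mean zero is a sum of two functions, each of which has high frequency for one of the segments.
\end{itemize}
A shield with a grating can therefore imitate, and hence cancel, any data produced inside it. The cost is polynomial and the remainder is exponentially small, so data of size $\eps$ are reduced to size $\exp(-\eps^{-c})$. The next shield does the same to the remainder. The idea of pairing oscillations of the unknown with oscillations of a coefficient goes back, in integral geometry, to Boman's non-injective weighted Radon transform \cite{Bo93}.

\subsection{Optimality of the number of logarithms}

For unknowns that vanish near the gratings we can match the lower bound, including its exponent. This completes the answer to (Q2).

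\begin{theorem}\label{thm:sharp}
Let $N \geq 1$. There are a real-analytic metric $g_1 \in \cM$ and a compact set $K \subset \Mi$, consisting of a disc and $N$ concentric annuli, such that every $C^\infty$ neighbourhood of $g_1$ contains a metric $g$ with $g=g_1$ near $K$ and the following property. For each $\delta>0$,
\begin{equation}\label{eq:sharp}
\norm{f}_{L^2} \leq C \Big(\log^{(N+1)} \frac{1}{\norm{I_g f}_{L^2}}\Big)^{-\delta}
\end{equation}
whenever $\supp f \subset K$, $\norm{f}_{H^\delta} \leq 1$ and $\norm{I_gf}_{L^2}$ is small. The estimate fails if the exponent $-\delta$ is replaced by any $-\beta<-\delta$, even when $I_g f$ is measured in $C^k$.
\end{theorem}

Our last result answers (Q3). Part (b) confirms the expectation of \cite{KRS21} mentioned above.

\begin{theorem}\label{thm:analytic}
Let $g \in \cM$ and $\delta>0$.
\begin{itemize}
\item[(a)] If $g$ is real-analytic near $M$, then $I_g$ is injective on $L^2(M)$, and \eqref{eq:sharp} holds with $N=0$ and $K=M$.
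\item[(b)] If $g$ is of Gevrey class $G^\sigma$, $\sigma \geq 1$, and has a conjugate pair in $\Mi$, then \eqref{eq:stab} implies $\omega(t) \gtrsim |\log t|^{-\beta}$ for $t$ small and every $\beta>\sigma\delta$.
\end{itemize}
\end{theorem}

Thus an arbitrarily small smooth perturbation of an analytic metric, supported away from the unknown, can turn one logarithm into $N+1$.

We point out the limits of these results. The lower bound \eqref{eq:limsup} holds along a sequence of noise levels, and for generic rather than all metrics of depth $N$. We prove matching upper bounds only in the situations of Theorems \ref{thm:sharp} and \ref{thm:analytic}. We make no claim about the Calder\'on, Gel'fand or boundary rigidity problems.

\subsection{Outline of the article}

Section \ref{sec:pre} collects standard facts. Sections \ref{sec:lens} and \ref{sec:cloak} treat the ingredients (i) and (ii), and prove the lower bounds. In Section \ref{sec:ex} we construct metrics of any depth and give an application to the transport equation. Section \ref{sec:upper} contains the upper bounds and does not use the preceding sections until the final proof.

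\subsection*{Notation}

We write $A \lesssim B$ for $A \leq CB$ with $C$ independent of the asymptotic parameters. The constants $C,c>0$ may change from line to line. Functions are complex valued, and Sobolev norms of functions on $M$ are those of their zero extensions to $\R^2$.

\section{Preliminaries}\label{sec:pre}

\subsection{The X-ray transform}

The facts in this subsection can be found in \cite{PSU23}. Let $SM$ be the unit circle bundle of $g \in \cM$. Let $X$ be the geodesic vector field, $V=\partial_\theta$ the generator of rotations, and $X_\perp=[X,V]$. These three fields form a frame, and $[X,X_\perp]=-K_gV$, where $K_g$ is the curvature. The rotation of $v$ by $\pi/2$ is denoted by $v^\perp$.

An oriented maximal geodesic is determined by its entry point and its angle with the inner normal. We thus identify the space of geodesics with $\cG=\partial M \times (-\frac\pi2,\frac\pi2)$. It carries the Liouville measure $\mu$, which depends only on the boundary metric. Reversing the orientation is an involution $\iota$ of $\cG$ without fixed points, and $If \circ \iota=If$, where $I=I_g$. Santal\'o's formula reads
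\begin{equation}\label{eq:santalo}
\int_{\cG} (If)\, w \,d\mu=\int_M f\, I^*w \,dV_g, \qquad I^*w(x)=\int_{S_xM} w(\gamma_{x,v})\,dv .
\end{equation}
In particular $I$ is bounded from $L^2(M)$ to $L^2(\cG,\mu)$.

We also apply $I$ to functions $q \in C_c^\infty(S\Mi)$, by integrating along orbits of $X$. Then $I(Xq)=0$. For $q$ supported in a fixed compact set we have $\norm{Iq}_{C^k} \lesssim \norm{q}_{C^k}$, locally uniformly with respect to $g$ in $C^{k+2}$.

Expand $u \in C^\infty(SM)$ as $u=\sum u_m$ with $Vu_m=imu_m$, and let $Hu=-i\sum \sgn(m)u_m$. The commutator formula of Pestov and Uhlmann \cite{PU05} states that
\begin{equation}\label{eq:PU}
HXu-XHu=X_\perp u_0+(X_\perp u)_0 .
\end{equation}

Finally, a compact surface with strictly convex boundary is non-trapping if and only if it admits a smooth strictly convex function (\cite{BGL02}, \cite[Lemma 2.2]{PSUZ19}). Hence every smooth metric that is $C^1$ close to a member of $\cM$ lies in $\cM$. In particular $\cM$ is a Baire space, and real-analytic metrics are dense in it.

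\subsection{Gevrey functions}

Let $\sigma>1$. The class $G^\sigma$ contains the analytic functions as well as cutoff functions \cite{Ro93}. It is preserved, with uniform bounds, by composition, by passing to implicit functions and by solving ordinary differential equations \cite{Ko79,Ko80}. If $a \in G^\sigma_c(\R)$, and $\Phi \in G^\sigma$ is real with $|\Phi'| \geq c$ on $\supp a$, then
\begin{equation}\label{eq:nonstat}
\Big|\int a(\theta) e^{i\lambda\Phi(\theta)}\,d\theta\Big| \lesssim e^{-c\lambda^{1/\sigma}},
\end{equation}
uniformly for $a,\Phi$ in bounded subsets of $G^\sigma$. To see this, take $\Phi$ as the variable of integration and use the decay of Fourier transforms of $G^\sigma_c$ functions.

\subsection{Flow boxes}\label{sec:box}

Let $g_0 \in \cM$ be of class $G^\sigma$ and let $\gamma_0:[0,T] \to \Mi$ be a geodesic segment. Choose $G^\sigma$ coordinates $z \in Q$ on a small transversal to $X$, where $Q \subset \R^2$ is an open square whose centre $z^0$ corresponds to $\gamma_0$. The flow then gives coordinates $(t,z) \in [0,T] \times Q$ on a \emph{flow box} in $SM$. In these coordinates $X=\partial_t$, and the Liouville volume is $\kappa(z)\,dz\,dt$ with $0<\kappa \in G^\sigma$.

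We call $g \in \cM$ \emph{compatible} if $g=g_0$ near $\partial M$ and near the projection of the box, and if $g$ is close to $g_0$ in $C^m$. Here $m$ is large compared with the number of derivatives being estimated. If $Q$ is small and $g$ is compatible, then $z$ is a chart on an open subset of $\cG$ that is disjoint from its image under $\iota$, and $d\mu=\kappa\,dz$ in this chart. The chart depends continuously on $g$. We use it to regard elements of $C_c^\infty(Q)$ as functions on $\cG$. \emph{All estimates below are uniform over compatible metrics.}

For $\zeta \in \R^2$ put
\[
y_\zeta(t)=V(\zeta \cdot z)(t,z^0).
\]
If $Xw=0$, then $XVw=X_\perp w$ and $XX_\perp w=-K_{g_0}Vw$. Hence $y_\zeta$ solves the Jacobi equation $y''+K_{g_0}y=0$. Since $X,X_\perp,V$ form a frame, $\zeta \mapsto y_\zeta$ is an isomorphism onto the space of solutions.

\section{Instability in the presence of conjugate points}\label{sec:lens}

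Throughout this section we work in a flow box as in Section \ref{sec:box}.

\subsection{Producing data of high frequency}

We first show that a plane wave on $\cG$ can be produced wherever $y_\zeta$ changes sign.

\begin{lemma}\label{lem:wave}
Let $\zeta_0 \neq 0$ and $t_\pm \in (0,T)$ satisfy $\pm y_{\zeta_0}(t_\pm)>0$. Let $U$ be a neighbourhood of the arc of $\gamma_0$ between $t_-$ and $t_+$. If $Q$ is small, there is an open cone $\Gamma \ni \zeta_0$ with the following property. Fix $\chi \in G_c^\sigma(Q)$ and put $F_\zeta=\chi(z)e^{i\zeta \cdot z}$. For $\zeta \in \Gamma$ with $|\zeta| \geq 1$ there is $\phi_\zeta \in C_c^\infty(U)$, independent of $g$, such that for each $k$
\begin{equation}\label{eq:wave}
\norm{\phi_\zeta}_{C^k} \lesssim |\zeta|^{k+1}, \qquad
\norm{I_g\phi_\zeta-F_\zeta-F_\zeta \circ \iota}_{C^k} \lesssim e^{-c|\zeta|^{1/\sigma}} .
\end{equation}
\end{lemma}

\begin{proof}
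Choose $\psi_\pm \in G^\sigma_c((0,T))$ with integral one, supported close to $t_\pm$. If these supports, $Q$ and $\Gamma$ are small, then
\begin{equation}\label{eq:sign}
\pm V(\zeta \cdot z) \geq c|\zeta| \quad \text{on } \supp \psi_\pm \times Q \text{ for } \zeta \in \Gamma .
\end{equation}
Let $\psi$ be the compactly supported primitive of $\psi_--\psi_+$, and let $A(x,v)=(x,-v)$. Define
\[
q_\pm=\psi_\pm(t)F_\zeta(z), \qquad u=\psi F_\zeta-(\psi F_\zeta) \circ A, \qquad \phi_\zeta=\tfrac{1}{2i}(X_\perp u)_0 .
\]
The support property and the first bound in \eqref{eq:wave} are clear.

The function $u$ is odd, so $u_0=0$. Moreover $Xu=q+q \circ A$ with $q=q_--q_+$. We apply $I$ to \eqref{eq:PU}. Since $Hu$ has compact support and $H$ commutes with $A$, we obtain
\[
2i\, I\phi_\zeta=I(HXu)=I(Hq)+I(Hq) \circ \iota .
\]
The $m$th Fourier coefficient of $q_\pm$ is an integral in $\theta$ with phase $\zeta \cdot z-m\theta$. If $\pm m \leq 0$, then by \eqref{eq:sign} the derivative of this phase has modulus at least $c(|\zeta|+|m|)$. By \eqref{eq:nonstat}, the coefficient and each of its $x$-derivatives are $O(\exp(-c(|\zeta|+|m|)^{1/\sigma}))$. Hence $Hq_\pm=\mp iq_\pm$, and so $Hq=i(q_-+q_+)$, up to errors $O(\exp(-c|\zeta|^{1/\sigma}))$ in $C^k(SM)$. As $Iq_\pm=F_\zeta$, the second bound follows.
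\end{proof}

A conjugate pair makes all directions $\zeta$ available at once. It is convenient to express high frequency by the vanishing of moments.

\begin{lemma}\label{lem:lens}
Suppose that $\gamma_0|_{(0,T)}$ contains a conjugate pair, and let $U$ be a neighbourhood of $\gamma_0([0,T])$. If $Q$ is small, the following holds for all $L \geq 1$. Let $F \in C_c^\infty(Q)$ satisfy $\int F p(z)\,d\mu=0$ for all polynomials $p$ of degree $\leq L$. Then there is $\phi \in C_c^\infty(U)$ with
\[
\norm{\phi}_{C^k} \lesssim \norm{F}_{C^{k+4}}, \qquad
\norm{I_g\phi-F-F \circ \iota}_{C^k} \lesssim e^{-cL^{1/\sigma}}\norm{F}_{C^0}.
\]
\end{lemma}

\begin{proof}
By Sturm's separation theorem every $y_\zeta$ with $\zeta \neq 0$ changes sign in $(0,T)$. Hence finitely many cones from Lemma \ref{lem:wave} cover $\R^2 \setminus \{0\}$. We take $Q$ so small that the lemma applies, for all of these cones, on the concentric square $Q'$ of twice the size.

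Let $\chi \in G^\sigma_c(Q')$ be equal to $1$ on $Q$. Expanding $\kappa F$ in a Fourier series on $Q'$ gives
\[
F=\sum_\zeta c_\zeta\, \frac{\chi}{\kappa}\, e^{i\zeta \cdot z}, \qquad c_\zeta=\frac{1}{|Q'|}\int F e^{-i\zeta \cdot z}\,d\mu ,
\]
where $\zeta$ runs over a lattice. We subtract from the exponential its Taylor polynomial of degree $L$ at $z^0$. If $|\zeta| \leq c_0L$ with $c_0$ small, this yields
\[
|c_\zeta| \lesssim \frac{(C|\zeta|)^{L+1}}{(L+1)!}\norm{F}_{C^0} \lesssim e^{-L}\norm{F}_{C^0}.
\]
So these terms may be discarded. Put $\phi=\sum_{|\zeta|>c_0L}c_\zeta\phi_\zeta$, where $\phi_\zeta$ is given by Lemma \ref{lem:wave} with amplitude $\chi/\kappa$. The claims follow from \eqref{eq:wave} and the bounds $|c_\zeta| \lesssim |\zeta|^{-k-4}\norm{F}_{C^{k+4}}$ and $|c_\zeta| \lesssim \norm{F}_{C^0}$.
\end{proof}

\subsection{The first logarithm}

\begin{lemma}\label{lem:seed}
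Let $\Omega_0 \Subset \Mi$ be an open set containing a $g_0$-geodesic segment with a conjugate pair. Fix $s$, $k$ and $\delta'>\delta>0$. For all large $\lambda$ there is $f_0 \in C_c^\infty(\Omega_0)$ such that, for all compatible $g$,
\[
\norm{f_0}_{H^{s+\delta}}=\tfrac12, \qquad \norm{f_0}_{H^s} \geq \lambda^{-\delta'}, \qquad \norm{I_gf_0}_{C^k} \leq e^{-c\lambda^{1/\sigma}} .
\]
\end{lemma}

\begin{proof}
Let $t_1,t_2$ be the conjugate times. Self-intersections of $\gamma_0$ are transversal, so after sliding the pair along $\gamma_0$ we may assume $\gamma_0(t_1) \neq \gamma_0(t_2)$. Choose a unit vector $\zeta_0$ with $y_{\zeta_0}(t_1)=y_{\zeta_0}(t_2)=0$. Both zeros are simple.

We apply Lemma \ref{lem:wave} near $t_1$ and near $t_2$, with $\zeta=\lambda\zeta_0$ and the same $\chi$, where $\chi(z^0)=1$. This gives functions $\phi^1,\phi^2$ with disjoint supports. Their difference $f=\phi^1-\phi^2$ satisfies
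\[
\norm{I_gf}_{C^k} \lesssim e^{-c\lambda^{1/\sigma}}, \qquad \norm{f}_{C^l} \lesssim \lambda^{l+1} \text{ for each } l .
\]
Since $|I_{g_0}\phi^1(\gamma_0)| \geq \frac12$, we also have $\norm{f}_{C^0} \gtrsim 1$. Testing against a bump of radius $c\lambda^{-2}$ at a maximum point of $|f|$ gives $\norm{f}_{H^s} \gtrsim \lambda^{-a}$ for some $a=a(s)$. By interpolation, for $l>s+\delta$,
\[
\frac{\norm{f}_{H^{s+\delta}}}{\norm{f}_{H^s}} \leq \Big(\frac{\norm{f}_{H^{l}}}{\norm{f}_{H^s}}\Big)^{\frac{\delta}{l-s}} \lesssim \lambda^{\delta\frac{l+1+a}{l-s}} .
\]
The last exponent is less than $\delta'$ when $l$ is large. It remains to put $f_0=f/(2\norm{f}_{H^{s+\delta}})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}(b)]
If $\sigma=1$, replace it by a slightly larger number, keeping $\beta>\sigma\delta$. Apply Lemma \ref{lem:seed} with $g_0=g$ and $\delta'=\beta/\sigma$, and choose $\lambda$ so that $\exp(-c\lambda^{1/\sigma})=t$.
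\end{proof}

\section{Instability through cloaking}\label{sec:cloak}

\subsection{Collars and gratings}

The geodesics meeting a compact subset of $\Mi$ form a compact set. Transversal crossings and simple zeros of Jacobi fields persist under perturbation. Therefore $\cU_N$ is open, and the curves $\Sigma_j$ of the shields may be taken to be analytic.

Let $g_0 \in \cU_N$. By the same compactness, each $\Sigma_j$ has a thin closed collar $\cC_j \subset \Omega_j \setminus \ol\Omega_{j-1}$, with analytic coordinates $(\vartheta,n) \in (\R/2\pi\mathbb{Z}) \times [-2,2]$, for which the following holds.
\begin{itemize}
\item[(S)] Every geodesic that meets $\ol\Omega_{j-1}$ has a segment in $\Omega_j \setminus \ol\Omega_{j-1}$ which meets $\cC_j$ in a single arc. This arc joins the two boundary curves, has $\dot n \neq 0$ and contains no conjugate pair. Before and after it there are subsegments $\gamma^-$ and $\gamma^+$, disjoint from $\cC_j$, each with a conjugate pair in its interior.
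\end{itemize}
Property (S) holds with the same collars for all metrics near $g_0$. We write $\cC=\bigcup_j\cC_j$, and $\cC' \subset \cC$ for the union of the thinner collars $\{|n| \leq 3/2\}$.

Assume from now on that $g_0$ is of class $G^\sigma$. Fix $\eta \in C_c^\infty((-1,1))$ with integral one. For small $r$ with $1/r \in \N$, define on $\cC_j$ the \emph{grating}
\[
h_{j,r}=\Big(\eta\Big(\frac{n+1}{r^2}\Big)+\eta\Big(\frac{n-1}{r^2}\Big)\Big)\sin\frac{\vartheta}{r},
\]
and extend it by zero. Given a large integer $P$ and small $r_1,\dots,r_N$, we consider
\begin{equation}\label{eq:metric}
g=\exp\Big(2\sum_{j=1}^N r_j^P h_{j,r_j}\Big)g_0 .
\end{equation}
Then $g=g_0$ outside $\cC'$, and $\norm{g-g_0}_{C^m} \lesssim \max_j r_j^{P-2m}$ if $P>2m$. The following estimate is the core of the mechanism.

\begin{proposition}\label{prop:cloak}
Let $k \in \N$, and let $P$ be sufficiently large in terms of $k$. There is $R>0$ such that the following holds for the metric \eqref{eq:metric}, provided $r_1,\dots,r_N$ are small enough. For $1 \leq j \leq N$ and $f \in C_c^\infty(\Omega_{j-1})$ there is $\phi \in C_c^\infty(\Omega_j \setminus \cC)$ with
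\[
\norm{\phi}_{C^k} \leq r_j^{-R}\,\norm{I_gf}_{C^{k+4}}, \qquad
\norm{I_g(f-\phi)}_{C^k} \leq \exp\big(-r_j^{-1/(4\sigma)}\big)\norm{I_gf}_{C^{k+4}} .
\]
\end{proposition}

We first draw the consequences and return to the proof afterwards.

\begin{proposition}\label{prop:tower}
Fix $s$, $\delta$, $k$, $\beta>\sigma\delta$ and $\nu \in \N$. Every $C^\infty$ neighbourhood of $g_0$ contains a metric $g$, equal to $g_0$ outside $\cC'$, for which there are $f \in C_c^\infty(\Omega_N \setminus \cC)$ and $t<1/\nu$ with
\begin{equation}\label{eq:tower}
\norm{f}_{H^{s+\delta}}<1, \qquad \norm{I_gf}_{C^k}<t, \qquad \norm{f}_{H^s}>\nu\big(\log^{(N+1)}\tfrac1t\big)^{-\beta}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:tower} using Proposition \ref{prop:cloak}]
We may assume $k \geq s+\delta$. Put $k_j=k+4(N-j)$. Choose $P$ so large that Proposition \ref{prop:cloak} applies for $k_1,\dots,k_N$, and that \eqref{eq:metric} lies in the given neighbourhood for small $r_j$. Let $R$ be the largest of the resulting exponents.

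Fix $\delta<\delta'<\beta/\sigma$. Let $f_0$ be given by Lemma \ref{lem:seed} with $k_0$ derivatives and a large $\lambda$. Define recursively
\[
\eps_0=e^{-c\lambda^{1/\sigma}}, \qquad r_j^{-1}=\big\lfloor \eps_{j-1}^{-1/(2R)} \big\rfloor, \qquad \eps_j=\exp\big(-r_j^{-1/(4\sigma)}\big).
\]
This determines $g$. For large $\lambda$ all $r_j$ are small and $\eps_j \leq \eps_{j-1}$. Also $g$ is compatible, so $\norm{I_gf_0}_{C^{k_0}} \leq \eps_0$.

Applying Proposition \ref{prop:cloak} for $j=1,\dots,N$ in turn gives $f_j \in C_c^\infty(\Omega_j \setminus \cC)$ with
\[
\norm{f_j-f_{j-1}}_{C^{k_j}} \leq \eps_{j-1}^{1/2}, \qquad \norm{I_gf_j}_{C^{k_j}} \leq \eps_j .
\]
Let $f=f_N$ and $t=2\eps_N$. Since $\norm{f-f_0}_{C^k} \leq N\eps_0^{1/2}$, we have $\norm{f}_{H^{s+\delta}}<1$ and $\norm{f}_{H^s} \geq \frac12\lambda^{-\delta'}$. On the other hand $\log\log(1/\eps_j) \gtrsim \log(1/\eps_{j-1})$ for each $j$, and so by induction
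\[
\log^{(N+1)}\tfrac1t \gtrsim \log\tfrac{1}{\eps_0} \gtrsim \lambda^{1/\sigma}.
\]
As $\delta'<\beta/\sigma$, the last inequality in \eqref{eq:tower} holds for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Openness was noted above, and $C^1$ density is Lemma \ref{lem:depth} below.

Fix rational $s$ and $\beta>\delta>0$, and integers $k,\nu$. The set of $g \in \cU_N$ for which \eqref{eq:tower} holds with some $f \in C_c^\infty(\Mi)$ and some $t<1/\nu$ is open. It is also dense, since Proposition \ref{prop:tower} applies to every analytic $g_0 \in \cU_N$ with $\sigma$ close to $1$. For $g$ in the intersection of these countably many sets, \eqref{eq:stab} implies \eqref{eq:limsup} for rational parameters. The general case follows by slightly decreasing $s$ and $\beta$ and increasing $s+\delta$.

For the injectivity, let $\mathcal{N}_\nu$ be the set of $g \in \cM$ such that $I_gf=0$ for some $f \in L^2(M)$ with $\norm{f}_{L^2} \leq 1$ and $\norm{f}_{H^{-1}} \geq 1/\nu$. This class of functions is weakly compact in $L^2(M)$. For $w \in C_c(\cG)$, the function $I_g^*w \in L^2(M)$ depends continuously on $g$. So $\mathcal{N}_\nu$ is closed by \eqref{eq:santalo}. By Theorem \ref{thm:analytic}(a) it contains no analytic metric, and it is therefore nowhere dense.
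\end{proof}

\subsection{The effect of a grating}

Fix $j$ and write $r=r_j$, $h=h_{j,r}$. Consider one segment as in (S). For a nearby $g_0$-geodesic let $z_1$ and $z_2$ be the values of $\vartheta$ at which it crosses $\{n=-1\}$ and $\{n=1\}$. The two crossing points are not conjugate, so $z=(z_1,z_2)$ is a $G^\sigma$ coordinate system on the nearby geodesics. We use it for flow boxes around both $\gamma^-$ and $\gamma^+$, and we fix a square $Q$ for which Lemma \ref{lem:lens} applies in both boxes.

The metric \eqref{eq:metric} is compatible with both boxes. A $g$-geodesic near our segment thus has coordinates $z^-$ in the first box and $z^+=S(z^-)$ in the second. For each $l$, the maps $S$ and $S^{-1}$ are bounded in $C^l$ uniformly in $r$, if $P$ is large in terms of $l$.

\begin{lemma}\label{lem:grating}
Let $P \geq 8$. There are smooth nowhere vanishing functions $m_1,m_2$ on $\ol Q$, independent of $r$, such that
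\begin{equation}\label{eq:S}
S(z)=z+r^{P+1}\Big(m_1(z)\cos\frac{z_2}{r},\ m_2(z)\cos\frac{z_1}{r}\Big)+O(r^{P+2}).
\end{equation}
\end{lemma}

\begin{proof}
Parametrized by $g_0$ arc length, the geodesics of $e^{2r^Ph}g_0$ are the orbits of $X+r^P dh(v^\perp)V$, where $X$ and $V$ refer to $g_0$. Along such an orbit $\dot z=r^Pdh(v^\perp)Vz$. Since $\norm{h}_{C^1} \lesssim r^{-2}$ and $\norm{h}_{C^2} \lesssim r^{-4}$, we get
\[
S(z)-z=r^P\int dh(v^\perp)\,Vz\,dt+O(r^{2P-6}),
\]
where the integral is taken along the $g_0$-geodesic with coordinates $z$.

In the collar write $v^\perp=a\,\partial_\vartheta+b\,v$, with $a,b$ smooth and $a \neq 0$. Then $dh(v^\perp)=a\,\partial_\vartheta h+b\,\frac{d}{dt}h$. After an integration by parts the second term contributes $O(r^2)$ to the integral, because $h$ is bounded and supported on time intervals of length $O(r^2)$.

On the interval near $n=-1$ we have $\vartheta=z_1+O(r^2)$. Hence the first term contributes there
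\[
r\cos\Big(\frac{z_1}{r}\Big)\frac{a\,Vz}{|\dot n|}+O(r^2),
\]
with the last factor evaluated at the crossing point. Rotating the direction at this point does not change $z_1$. So $Vz_1=0$ there, and consequently $Vz_2 \neq 0$. The interval near $n=1$ is treated in the same way, with the indices exchanged.
\end{proof}

We can now prove statement (ii) of the introduction.

\begin{lemma}\label{lem:split}
Let $l \in \N$ and let $P$ be large in terms of $l$. There is $R>0$ such that the following holds for small $r$, with $L=\lfloor r^{-1/3} \rfloor$. Let $F$ be a smooth function on $\cG$, compactly supported in $\{z^- \in Q\}$, with $\int F\,d\mu=0$. Then $F=F^-+F^+$, where $F^\pm$ is smooth and compactly supported in $\{z^\pm \in Q\}$, and
\[
\norm{F^\pm}_{C^l} \leq r^{-R}\norm{F}_{C^l}, \qquad \int F^\pm p(z^\pm)\,d\mu=0 \ \text{ for all polynomials $p$ of degree} \leq L .
\]
\end{lemma}

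\begin{proof}
We work in the coordinate $z=z^-$. Let $Q_d$ be the set of points of $Q$ at distance at least $d$ from $\partial Q$, and let $\norm{\cdot}$ be the supremum norm on $Q$. By \eqref{eq:S} we have $S(Q_{r/2}) \subset Q$.

Markov's inequality \cite[Chapter 4]{DL93}, applied in each variable, gives $\norm{\nabla p} \lesssim L^2\norm{p}$ for polynomials of degree $\leq L$. Since $rL^2 \to 0$, it follows that
\begin{equation}\label{eq:grid}
\norm{p} \leq 2\sup_Y|p| \quad \text{whenever $Y \subset Q$ is $O(r)$-dense in $Q$.}
\end{equation}

\emph{Step 1: Polynomials do not pass through the grating.} Let $p_1,p_2$ have degree $\leq L$. Put $E=p_1-p_2 \circ S$ and $e=\sup_{Q_r}|E|$. We claim that
\begin{equation}\label{eq:nopass}
\norm{\nabla p_1}+\norm{\nabla p_2} \lesssim r^{-P-1}e .
\end{equation}
Let $B=\norm{\nabla p_2}$. By Taylor's formula, Markov's inequality and \eqref{eq:S}, on $Q_r$ we have
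\[
E=p_1-p_2-r^{P+1}\Big(m_1\cos\frac{z_2}{r}\,\partial_1p_2+m_2\cos\frac{z_1}{r}\,\partial_2p_2\Big)+O(r^{P+2}B).
\]
Evaluate this at the points of $Q_r$ where both cosines vanish. By \eqref{eq:grid} we get
\[
\norm{p_1-p_2} \lesssim e+r^{P+2}B .
\]
Next evaluate it at the points where one cosine is $0$ and the other is $1$, and apply \eqref{eq:grid} to $\partial_1p_2$ and $\partial_2p_2$. This gives $r^{P+1}B \lesssim e+r^{P+2}B$. For small $r$ we conclude that $B \lesssim r^{-P-1}e$ and $\norm{p_1-p_2} \lesssim e$. Markov's inequality for $p_1-p_2$ completes the proof of \eqref{eq:nopass}.

\emph{Step 2: Duality.} Let $\mathcal{E}$ be the finite dimensional space of the functions $E=p_1-p_2 \circ S$ on $Q_{r/2}$, with the norm
\[
\norm{E}_*=\sup\Big\{\Big|\int E\varphi\,d\mu\Big| : \varphi \in C_c^\infty(Q_{r/2}^{\mathrm{int}}),\ \norm{\varphi}_{C^l} \leq 1\Big\}.
\]
By \eqref{eq:nopass} we have $|\nabla E| \lesssim r^{-P-1}e$ on $Q_{r/2}$. Testing with a bump of radius $cr^{P+1}$, centred at a point of $Q_r$ where $|E|=e$, gives $e \lesssim r^{-(P+1)(l+2)}\norm{E}_*$. Since $F$ has mean zero, we obtain
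\[
\Big|\int Fp_1\,d\mu\Big| \lesssim \norm{F}_{C^0}\norm{\nabla p_1} \lesssim r^{-(P+1)(l+3)}\norm{F}_{C^0}\norm{E}_* .
\]
Thus $E \mapsto \int Fp_1\,d\mu$ is a well defined linear functional on $\mathcal{E}$, with the indicated bound on its norm.

The functionals $E \mapsto \int E\varphi\,d\mu$ with $\norm{\varphi}_{C^l} \leq 1$ form a balanced convex set whose closure is the unit ball of $\mathcal{E}^*$. In finite dimensions such a set contains the open unit ball. Hence there is $F^+ \in C_c^\infty(Q_{r/2}^{\mathrm{int}})$ with $\norm{F^+}_{C^l} \lesssim r^{-(P+1)(l+3)}\norm{F}_{C^0}$ and
\[
\int F^+(p_1-p_2 \circ S)\,d\mu=\int Fp_1\,d\mu \quad \text{for all } p_1,p_2 .
\]
Taking $p_1=0$ gives the moment conditions for $F^+$. Taking $p_2=0$ gives those for $F^-=F-F^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cloak}]
Let $\mathcal{K} \subset \cG$ be the set of $g_0$-geodesics that meet $\ol\Omega_{j-1}$. It is compact and connected. To each of its points we attach two flow boxes as above, and an open neighbourhood $\mathcal{V}$ which is relatively compact in the set $\{z^- \in Q\}$ defined by $g_0$. Finitely many of these neighbourhoods $\mathcal{V}_1,\mathcal{V}_2,\dots$ cover $\mathcal{K}$. We number them so that each one after the first meets an earlier one.

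If all $r_i$ are small, then each $\mathcal{V}_i$ lies in the corresponding set $\{z^- \in Q\}$ for $g$. Moreover the $g$-geodesics meeting $\ol\Omega_{j-1}$ lie in a fixed compact subset of $\bigcup \mathcal{V}_i$.

Fix $\phi_0 \in C_c^\infty(\Omega_0)$ with $\int\phi_0\,dV_g=1$, and put $a=\int f\,dV_g$. By \eqref{eq:santalo} we have $|a| \lesssim \norm{I_gf}_{C^0}$, and $F=\frac12I_g(f-a\phi_0)$ has mean zero. Split $F$ by a fixed partition of unity subordinate to the $\mathcal{V}_i$. Starting from the last piece, move the mean of each piece to an earlier one, using a fixed bump function supported in the overlap. This gives
\[
F=\sum_i F_i, \qquad F_i \in C_c^\infty(\mathcal{V}_i), \qquad \int F_i\,d\mu=0, \qquad \norm{F_i}_{C^{k+4}} \lesssim \norm{I_gf}_{C^{k+4}} .
\]

Apply Lemma \ref{lem:split} with $l=k+4$ to each $F_i$. Then apply Lemma \ref{lem:lens} to $F_i^\pm$ in the box around $\gamma^\pm$. We obtain $\phi_i^\pm \in C_c^\infty(\Omega_j \setminus \cC)$, and we set
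\[
\phi=a\phi_0+\sum_i(\phi_i^-+\phi_i^+).
\]
Since $F \circ \iota=F$, we have $\sum_i(F_i+F_i \circ \iota)=I_g(f-a\phi_0)$. Therefore
\[
\norm{\phi}_{C^k} \lesssim r^{-R}\norm{I_gf}_{C^{k+4}}, \qquad
\norm{I_g(f-\phi)}_{C^k} \lesssim r^{-R}\exp\big(-cr^{-1/(3\sigma)}\big)\norm{I_gf}_{C^{k+4}} .
\]
After increasing $R$, this is the claim for small $r$.
\end{proof}

\section{Examples and applications}\label{sec:ex}

\subsection{Metrics of arbitrary depth}

A shortest path from a point to the boundary has no conjugate pair in its interior. So one cannot place conjugate pairs on all half-geodesics leaving a point. It is enough, however, to treat one half of each geodesic.

\begin{lemma}\label{lem:depth}
The set $\cU_N$ is $C^1$ dense in $\cM$. When approximating the Euclidean metric, one can take the $\Omega_j$ to be discs and the $\Sigma_j$ to be circles, all centred at the origin.
\end{lemma}

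\begin{proof}
\emph{Step 1: One shield.} Let $(r,\vartheta)$ be polar coordinates and $g_e$ the Euclidean metric. Let $W$ be smooth and $2\pi$-periodic with $W(u)=-u^2/2$ for $|u| \leq 2$. Let $q$ be smooth, supported in $[1,4]$, and positive and nondecreasing on $(1,3]$. We take $q$ so large on $[\frac32,3]$ that every solution of
\begin{equation}\label{eq:lin}
(r^2y')'+qy=0
\end{equation}
has two zeros in $(\frac32,2)$ and two in $(2,3)$. For large odd $m$ put
\[
g_m=\big(1+m^{-2}q(r)W(m\vartheta)\big)^2g_e .
\]
Then $\norm{g_m-g_e}_{C^1} \lesssim 1/m$.

Write curves as graphs $\vartheta=u(r)/m$, and let $\mathcal{L}_m(r,u,u')\,dr$ be their length element. As $m \to \infty$,
\[
m^2(\mathcal{L}_m-1) \to \tfrac12r^2(u')^2+qW(u)
\]
in $C^\infty$ on compact sets. The geodesic equation and its linearization thus converge to $(r^2u')'=qW'(u)$ and its linearization.

A ray from the origin has $u'(1)=0$. Suppose that $|u(1)| \leq \pi/2$. As long as $|u| \leq 2$, the limit equation is \eqref{eq:lin}. Along its solutions the quantity $u^2+r^2(u')^2/q$ is nonincreasing on $(1,3]$, because $r^2q$ is nondecreasing. It tends to $u(1)^2$ as $r \downarrow 1$, because $|u'(r)| \lesssim (r-1)q(r)$. Hence $|u| \leq \pi/2$ on $[1,3]$, and the linearized equation is \eqref{eq:lin} as well. For large $m$, the ray therefore crosses the circles $\{r=\text{const}\}$, $1 \leq r \leq 3$, transversally. It has a conjugate pair in $\{\frac32<r<2\}$ and another in $\{2<r<3\}$.

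Since $m$ is odd, passing to the opposite ray changes $u(1)$ by $\pi$ modulo $2\pi$. So at least one half of every geodesic through the origin has the above property.

Fix $m$. Let the metric in a small disc $B_d$ be changed in any way that keeps it within a fixed small $C^1$ distance of $g_e$. Geodesics then cross $B_d$ with a deflection $O(d)$. By continuity and compactness there is $d=d(m)$ such that, for every such change, $B_{d'} \setminus \ol{B_d}$ is a shield for all $d' \geq 5$, with $\Sigma=\{r=2\}$.

\emph{Step 2: Nesting.} Given a metric in $\cM$, we first make it Euclidean near an interior point. In normal coordinates this is done by a cutoff, and the change is small in $C^1$.

A copy of $g_m$ scaled by a factor $\tau$ differs from $g_e$ by $O(1/(m\tau))$ in $C^1$. So we can insert a copy in an arbitrarily small disc, with an arbitrarily small $C^1$ change, by choosing $m$ after $\tau$. We insert a second copy inside the inner disc of the first one, and continue in this way. After $N+1$ steps the outer $N$ copies provide the shields, and the innermost copy provides a conjugate pair in $\Omega_0$. The new metric lies in $\cM$, since it is $C^1$ close to the given one.
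\end{proof}

\subsection{An inverse problem for the transport equation}

The instability passes to a nonlinear problem considered in \cite[Section 6.2.4]{KRS21}. For a real potential $q \in C(M)$, let $\Lambda_q$ map the incoming boundary values of a solution of $Xu+qu=0$ to its outgoing boundary values.

\begin{corollary}
For the metrics in Theorem \ref{thm:main} the map $q \mapsto \Lambda_q$ is injective. However, no estimate
\[
\norm{q_1-q_2}_{H^s} \leq C\Big(\log^{(N)}\frac{1}{\norm{\Lambda_{q_1}-\Lambda_{q_2}}_{L^2 \to L^2}}\Big)^{-\beta}, \qquad \beta>0,
\]
holds for all smooth $q_1,q_2$ in the unit ball of $H^{s+\delta}$ with sufficiently close data.
\end{corollary}

\begin{proof}
The operator $\Lambda_q$ is multiplication by $e^{-I_gq}$ followed by the scattering relation. This gives the injectivity, and $\norm{\Lambda_q-\Lambda_0} \lesssim \norm{I_gq}_{C^0}$ when the right hand side is at most $1$. Applying the estimate to the real and imaginary parts of $f$, with $q_2=0$, would contradict Theorem \ref{thm:main}.
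\end{proof}

\section{Stability in analytic layers}\label{sec:upper}

We now show that an analytic layer of any thickness costs only one logarithm.

\begin{proposition}\label{prop:upper}
Let $\rho$ be a strictly convex function for $g \in \cM$. Let $K',K'' \subset \Mi$ be compact, with $K''$ possibly empty. Put $a=\min_{K'}\rho$ and $b=\max_{K'}\rho$. Assume that $\rho<a$ on $K''$ and that $g$ is real-analytic near $\{a \leq \rho \leq b\}$. Let $\lambda \geq 1$, and let $f=f'+f''$ satisfy
\begin{equation}\label{eq:class}
\supp f' \subset K', \quad \supp f'' \subset K'', \quad \norm{f}_{L^2} \leq 1, \quad \norm{I_gf}_{L^2} \leq e^{-\lambda}.
\end{equation}
Then $\norm{\widehat{f'}}_{L^2(\{|\xi| \leq c\lambda\})} \lesssim e^{-c\lambda}$.
\end{proposition}

The proof combines three known ideas. As in \cite{LL19}, only the smallness of low frequencies is propagated. Step 2 below is a localized form of the inversion formula in \cite{PU04}. Step 3 is the argument behind the microlocal Holmgren theorem \cite{Sj82}, which was used quantitatively for the Radon transform in \cite{CDR14}.

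\begin{proof}
For $\tau \geq 1$ and $y \in \mathbb{C}^2$ put
\[
f_\tau(y)=e^{\Delta/(2\tau)}f(y)=\frac{\tau}{2\pi}\int e^{-\tau(y-x)^2/2}f(x)\,dx .
\]
Call a point of $\R^2$ \emph{good} if there are $C,c>0$ and a fixed neighbourhood on which $|f_\tau| \leq Ce^{-c\tau}$, for all $f,\lambda$ as in \eqref{eq:class} and all $1 \leq \tau \leq c\lambda$. Points outside $K' \cup K''$ are good.

It suffices to prove that all points of $K'$ are good. Indeed, $f'_\tau=f_\tau-f''_\tau$ is then exponentially small near $K'$, and it is trivially so away from $K'$. Thus $\norm{f'_\tau}_{L^2(\R^2)} \lesssim e^{-c\tau}$ for $\tau=c\lambda$, and the claim follows from Plancherel's theorem.

Suppose that $K'$ contains a point which is not good. Let $\mathcal{B}$ be the compact set of all such points in $\R^2$, and let $x_0$ maximize $\rho$ on $\mathcal{B}$. Then $x_0 \in K'$. We will show that $x_0$ is good.

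\emph{Step 1: Test functions.} Call $\varphi$ \emph{$n$-regular} if $|\partial^\alpha\varphi| \leq (An)^{|\alpha|}$ for $|\alpha| \leq 2n$, with $A$ independent of $n$. There are $n$-regular cutoffs between any compact set and any neighbourhood of it \cite[Theorem 1.4.2]{Ho90}. A function with a holomorphic extension bounded by $1$ is $n$-regular. The property is preserved by products and by composition with analytic maps, see the proof of \cite[Proposition 8.4.1]{Ho90}.

We claim that if $\varphi$ is $n$-regular and supported in a fixed compact set of good points, then
\begin{equation}\label{eq:test}
\Big|\int f\varphi\,dx\Big| \lesssim e^{-n} \quad \text{for } n \leq c\lambda .
\end{equation}
Let $\tilde\varphi=\sum_{l<n}\frac{1}{l!}(-\Delta/2\tau)^l\varphi$. It is supported in $\supp\varphi$ and bounded by $e^{A^2n^2/\tau}$. Since $0 \leq 1-e^{-t}\sum_{l<n}t^l/l! \leq t^n/n!$ for $t \geq 0$, Plancherel's theorem gives $\norm{\varphi-\tilde\varphi_\tau}_{L^2} \lesssim (eA^2n/\tau)^n$. Now
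\[
\int f\varphi\,dx=\int f_\tau\tilde\varphi\,dx+\int f(\varphi-\tilde\varphi_\tau)\,dx ,
\]
and \eqref{eq:test} follows by taking $\tau$ to be a large multiple of $n$.

\emph{Step 2: The conormal direction.} Let $\xi_0$ be the unit vector in the direction of the Euclidean gradient of $\rho$ at $x_0$. If this gradient vanishes, then $x_0$ is the minimum point of $\rho$, so $\mathcal{B}=\{x_0\}$, and we take any unit vector. Put
\[
\Theta(x)=(\det g(x))^{-1/2}\exp\big(i\tau\xi_0 \cdot x-\tau|x-y|^2/2\big).
\]
We claim that for real $y$ near $x_0$,
\begin{equation}\label{eq:conormal}
\Big|\int f\Theta\,dV_g\Big| \lesssim e^{-c_1\tau}, \qquad 1 \leq \tau \leq c\lambda .
\end{equation}

We begin with an observation. Along an analytic arc $x(t)$ near $x_0$ we have, for small real $t'$,
\[
\log|\Theta(x(t+it'))| \leq \tau\big(-\tfrac12|x(t)-y|^2-t'\,\xi_0 \cdot \dot x(t)+Ct'^2\big)+C .
\]
Suppose that the arc is embedded, that its end points differ from $x_0$, and that $\xi_0 \cdot \dot x \neq 0$ at $x_0$ if the arc passes through $x_0$. Shifting the contour shows that the integral of $\Theta$ along the arc, against any analytic amplitude, is $O(e^{-c\tau})$. This is uniform over compact families of arcs and over $y$ near $x_0$. We call such arcs \emph{harmless}.

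Let $\gamma_0$ be the geodesic with $\gamma_0(0)=x_0$ and $\xi_0 \cdot \dot\gamma_0(0)=0$, oriented so that $\xi_0 \cdot \dot\gamma_0(0)^\perp>0$. Let $(e_1,e_2)$ be an analytic positive orthonormal frame near $x_0$ with $e_1(x_0)=\dot\gamma_0(0)$, and let $\theta$ be the angle with $e_1$. Fix a small $r>0$. For $x$ in the geodesic ball $U$ of radius $r/10$ around $x_0$ put
\[
w(x,\theta)=\int_{-r}^r d\Theta\big(\dot\gamma_{x,\theta}(t)^\perp\big)\,dt .
\]
We show that
\begin{equation}\label{eq:inv}
\int_{-\pi/2}^{\pi/2}w(x,\theta)\,d\theta=2\pi i\,\Theta(x)+O(e^{-c\tau}), \qquad x \in U .
\end{equation}

Use normal coordinates $Y=t(\cos\theta,\sin\theta)$ at $x$, and let $J(Y)$ be the volume density. By Gauss' lemma the matrix $g_{ij}-\delta_{ij}$ annihilates $Y$. It is therefore an analytic multiple of $Y^\perp \otimes Y^\perp$, and so $1/J=1+|Y|^2\ell(Y)$ with $\ell$ analytic. Since $\partial_\theta\gamma_{x,\theta}(t)=tJ\,\dot\gamma_{x,\theta}(t)^\perp$, we get
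\[
d\Theta(\dot\gamma^\perp)=\frac{\partial_\theta\Theta}{tJ}=\partial_\theta\Big(\frac{\Theta}{tJ}\Big)-t\,\Theta\,\partial_\theta\ell .
\]
The left hand side of \eqref{eq:inv} thus equals
\[
2\ \mathrm{p.v.}\!\int_{-r}^r\frac{\Theta}{J}(0,t)\,\frac{dt}{t}\;-\int_{|Y|<r}\sgn(Y_1)\,\Theta\,(Y_1\partial_2\ell-Y_2\partial_1\ell)\,dY .
\]
The chords $\{Y_1=\text{const}\}$ are harmless, so the second integral is $O(e^{-c\tau})$. In the first one we shift the contour upwards and pick up half of the residue at $t=0$. This proves \eqref{eq:inv}.

By strict convexity $\rho(\gamma_0(t))>\rho(x_0)$ for $t \neq 0$, so these points of $\gamma_0$ are good. Also $g$ is analytic near the smallest arc of $\gamma_0$ that contains $\gamma_0 \cap (K' \cup K'')$, since $a \leq \rho \leq b$ on this arc. Take a thin analytic flow box $(t,z)$ around a slightly longer arc, with $t=0$ at $x_0$. Let $\tilde w(z)$ be the value of $w$ at the point $(0,z)$. It has a holomorphic extension bounded by $e^{C\tau}$.

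Choose $n$-regular cutoffs as follows: $\chi_1(z)$ equals $1$ near $z^0$; $\chi_2(t)$ equals $1$ at all times when the box lies over $K' \cup K'' \cup U$; and $\chi(x)$ is supported in $U$ and equals $1$ near $x_0$. We fix $\chi$ before choosing the width of the box. Put
\[
\Psi(x)=\int_{S_xM}\chi_1(z)\chi_2(t)\tilde w(z)\,dv .
\]
Over $U$ we have $\tilde w=w+O(e^{-c\tau})$ in the box, because the two integrals differ by arcs away from $x_0$. If $|\theta| \leq \pi/2$ and the cutoff $\chi_1\chi_2$ is not $1$ at $(x,\theta)$, then the arc defining $w(x,\theta)$ is harmless. So \eqref{eq:inv} gives $\Psi=2\pi i\Theta+O(e^{-c\tau})$ on $U$. By Santal\'o's formula,
\[
2\pi i\int f\Theta\,dV_g=\int_{\cG}(I_gf)\,\chi_1\tilde w\,d\mu-\int f(1-\chi)\Psi\,dV_g+O(e^{-c\tau}).
\]
The first term is $O(e^{C\tau-\lambda})$. The function $e^{-C\tau}(1-\chi)\Psi$ is $n$-regular, and it is supported in a fixed compact set of good points if the box is thin. By \eqref{eq:test} the second term is $O(e^{C\tau-n})$. Taking $n$ to be a large multiple of $\tau$ proves \eqref{eq:conormal}.

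\emph{Step 3: Continuation to frequency zero.} Let $\eps>0$, and let $\mathcal{B}_\eps$ be the $\eps$-neighbourhood of $\mathcal{B}$. Split the integral defining $f_\tau$ by an $n$-regular cutoff which equals $1$ near $\mathcal{B}$ and is supported in $\mathcal{B}_\eps$. Apply \eqref{eq:test} to the outer part, with $n$ a large multiple of $\tau$. For $y$ in a bounded subset of $\mathbb{C}^2$ and $\tau \leq c_\eps\lambda$, this gives
\begin{equation}\label{eq:growth}
|f_\tau(y)| \leq C_\eps\tau\exp\Big(\frac\tau2\big(|\Imm y|^2-\dist(\Ree y,\mathcal{B}_\eps)^2\big)\Big).
\end{equation}
By the choice of $x_0$ and $\xi_0$, there is $r_0>0$ with $\dist(x_0+t\xi_0,\mathcal{B})=t$ for $0 \leq t \leq r_0$.

For real $y'$ with $|y'| \leq \eps$, consider the subharmonic function
\[
\psi(p)=\frac1\tau\log\big|e^{\tau p^2/2}f_\tau(x_0+y'+p\xi_0)\big|
\]
on the rectangle $\{-d \leq \Ree p \leq r_0,\ |\Imm p| \leq 1\}$. Up to terms that are $o(1)$ as $\tau \to \infty$, \eqref{eq:growth} gives $\psi \leq d^2+C\eps$ on the whole rectangle. By \eqref{eq:conormal} we also have $\psi \leq -c_1/2$ on a segment $[i+r_1/2,\,i+r_1]$ of the upper side. Here $c_1$ and $r_1$ do not depend on $d$ or $\eps$.

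By Hopf's lemma the harmonic measure of this segment at $p=0$ is at least $cd$. Therefore
\[
\psi(0) \leq d^2+C\eps-c\,c_1d+o(1).
\]
Choosing first $d$ and then $\eps$ small makes the right hand side less than a fixed negative number. Thus $x_0$ is good, which is a contradiction.
\end{proof}

If in addition $\norm{f'}_{H^\delta} \lesssim 1$, then Proposition \ref{prop:upper} gives
\begin{equation}\label{eq:onelog}
\norm{f'}_{L^2} \lesssim \lambda^{-\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:analytic}(a)]
Extend $g$ analytically to a slightly larger disc, which is again non-trapping with strictly convex boundary, and in which no geodesic re-enters $M$. Extending $f$ by zero does not change $\norm{If}_{L^2}$. Apply Proposition \ref{prop:upper} in the larger disc with $K'=M$ and $K''=\emptyset$. The estimate is \eqref{eq:onelog}, and injectivity follows by letting $\lambda \to \infty$.
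\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Lemma \ref{lem:depth} and openness, there is an analytic $g_1 \in \cU_N$ for which $\rho=|x|^2$ is strictly convex, the $\Omega_j$ are discs and the $\cC_j$ are annuli, all centred at the origin. Let
\[
K=\ol\Omega_N \setminus \cC^{\mathrm{int}}=K_0 \cup \dots \cup K_N ,
\]
with the components numbered from the inside. Let $\mathcal{X}$ be the set of smooth metrics in a small open neighbourhood of $g_1$ that agree with $g_1$ outside $\cC'$.

The set $\mathcal{X}$ is a Baire space. Metrics of class $G^\sigma$ are dense in it for every $\sigma>1$, by cutting off and mollifying $g-g_1$. By Proposition \ref{prop:tower} and the argument in the proof of Theorem \ref{thm:generic}, a residual set of $g \in \mathcal{X}$ satisfies \eqref{eq:limsup} even when \eqref{eq:stab} is only required for $f$ supported in $K$. This proves the last assertion of the theorem.

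Now let $g \in \mathcal{X}$, and let $f=f^0+\dots+f^N$ with $\supp f^j \subset K_j$ and $\norm{f}_{H^\delta} \leq 1$. Then $\norm{f^j}_{H^\delta} \lesssim 1$, and $g$ is analytic near each $K_j$. Suppose that
\[
\norm{I_g(f^0+\dots+f^j)}_{L^2} \leq e^{-\lambda_j}
\]
with $\lambda_j$ large. By \eqref{eq:onelog} we have $\norm{f^j}_{L^2} \lesssim \lambda_j^{-\delta}$. Since $I_g$ is bounded on $L^2$, the hypothesis then holds for $j-1$ with $\lambda_{j-1}=\frac\delta2\log\lambda_j$. Starting from $\lambda_N=\log(1/\norm{I_gf}_{L^2})$, we arrive at $\norm{f}_{L^2} \lesssim \lambda_0^{-\delta}$ with $\lambda_0 \gtrsim \log^{(N+1)}(1/\norm{I_gf}_{L^2})$. This is \eqref{eq:sharp}.
\end{proof}

\end{document}
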